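\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\A}{\mathbb A}

\begin{document}

\title{N\'eron models of curves over noetherian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

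\begin{abstract}
We determine the integral noetherian schemes $S$ such that every smooth proper curve of positive genus, over the function field of any integral smooth $S$-scheme, has a N\'eron model in the category of algebraic spaces. They are those for which the local rings of smooth $S$-schemes are factorial and lose no second local cohomology in finite extensions. If such an $S$ is excellent, all smooth affine curves other than the affine line have N\'eron models too. Over a normal variety of characteristic zero, the N\'eron model of a proper curve of genus at least two is of finite type whenever it exists. This fails in genus one and in positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

N\'eron models were first constructed for abelian varieties over the function field of a Dedekind scheme (see \cite{BLR}). Liu and Tong \cite{LT} showed that curves have them as well. For a smooth proper curve of positive genus, the N\'eron model is the smooth locus of the minimal regular model. Over an excellent Dedekind scheme, every smooth affine curve other than $\A^1$ has a N\'eron model locally of finite type. Our purpose is to find all the noetherian base schemes over which the existence theorem of Liu and Tong remains true.

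Let $S$ be an integral noetherian scheme with field of functions $K$. When $\dim S>1$, separated N\'eron models need not exist even for Jacobians \cite{Ho1}. As in \cite{Po2}, we therefore call N\'eron model any smooth algebraic space with the N\'eron mapping property (Definition~\ref{def-nm}). The closest earlier work is Poiret's thesis \cite{Po1}. There N\'eron models of curves are constructed over regular excellent bases, assuming nodal reduction and restrictions on the rational components of the fibers. Jacobians of nodal curves are treated in \cite{Ho1}, \cite{HMOP} and \cite{Po2}, and Lagrangian fibrations in \cite{Kim}. Our first theorem assumes nothing on the reduction of the curves, and nothing on the singularities, the characteristic or the excellence of $S$.

\begin{theorem}[Theorems \ref{suff} and \ref{nec}]\label{main}
For an integral noetherian scheme $S$, the following are equivalent.
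\begin{enumerate}[{\rm (a)}]
\item For every integral smooth $S$-scheme $T$ of finite type, every smooth, proper, geometrically connected curve of positive genus over $K(T)$ has a N\'eron model over $T$.
\item Every local ring $(R,\m)$ of a smooth $S$-scheme is factorial, and $H^2_\m(R)\to H^2_\m(R')$ is injective for every finite extension of domains $R\subseteq R'$.
\end{enumerate}
\end{theorem}

We refer to the second property as \emph{condition} (b). It holds for many singular schemes, and it is sensitive to the characteristic.

\begin{corollary}[\S\ref{nec-s}]\label{examples}
\leavevmode
\begin{enumerate}[{\rm (1)}]
\item Property {\rm (a)} holds if $S$ is regular, and more generally if $S$ is a local complete intersection which is regular in codimension $\le3$.
\item A $\mathbb Q$-scheme $S$ has property {\rm (a)} if and only if all smooth $S$-schemes are locally factorial.
\item The surface $x^2+y^3+z^5=0$ over an algebraically closed field has property {\rm (a)} if and only if the characteristic is not $2$, $3$ or $5$.
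\end{enumerate}
\end{corollary}

The same proof handles affine curves, with no separability assumption on their points at infinity.

\begin{theorem}[\S\ref{suff-proof}]\label{all}
Suppose $S$ is excellent, has infinitely many points and satisfies condition {\rm (b)}. A smooth geometrically connected curve over $K$ has a N\'eron model over $S$ if and only if it is neither a projective conic nor $\A^1_K$.
\end{theorem}

Over a Dedekind scheme, the N\'eron model of a proper curve is of finite type. In the last part of the paper we examine this property in higher dimension. For separated N\'eron models of Jacobians it was studied in \cite{Ho2}.

\begin{theorem}[\S\ref{ft-s}]\label{ft}
Let $S$ be a normal variety over a field of characteristic $0$. If a smooth, proper, geometrically connected curve of genus $\ge2$ over $K$ has a N\'eron model over $S$, then this model is of finite type.
\end{theorem}

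Already for $S=\A^2$, the conclusion fails in genus $1$ and in positive characteristic (Example~\ref{not-ft}). We leave open whether it holds when $S$ is flat and of finite type over $\mathbb Z$.

Here is the plan. In \S\ref{basic} we use the models of Liu and Tong in codimension one to define formal coordinates at a point of a curve. In \S\ref{crit-s} we show, over any normal base, that a given curve has a N\'eron model exactly when such coordinates exist (Theorem~\ref{crit}). The obstructions to finding them lie in $H^2_\m(R)$. In \S\ref{suff-s} we control these obstructions by the positivity of the cotangent line on the moduli of stable pointed curves. The necessity of condition (b) is proved in \S\ref{nec-s}, and Theorem~\ref{ft} in \S\ref{ft-s}.

\medskip
\noindent{\bf Notation.} Throughout, $S$ is an integral noetherian scheme with generic point $\eta=\Spec K$. A \emph{curve} over a field is smooth, separated and geometrically connected. For an $S$-scheme $Y$ and $\xi\in S$ we put $Y_{(\xi)}=Y\times_S\Spec\cO_{S,\xi}$. A \emph{test ring} is a local ring $R$ of a smooth $S$-scheme; we write $R_K=R\otimes_{\cO_S}K$. An \emph{alteration} is a projective, surjective, generically finite morphism of integral schemes. ``Almost all'' means all but finitely many.

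\section{Basic properties}\label{basic}

\begin{definition}\label{def-nm}
Let $X$ be a curve over $K$. A \emph{N\'eron model} of $X$ over $S$ is a smooth algebraic space $N\to S$, with an isomorphism $N_K\cong X$, such that
$$\Mor_S(Y,N)\to\Mor_K(Y_K,X)$$
is bijective for every smooth $S$-scheme $Y$.
\end{definition}

N\'eron models are unique and their existence is local on $S$. They commute with smooth base change, localization and strict henselization. The mapping property extends to filtered limits of affine smooth $S$-schemes. All this follows from the usual descent and limit arguments (\cite{LT}, \S2; \cite{Po2}, \S2). We will use two more standard facts.

\begin{remark}\label{facts}
\leavevmode
\begin{enumerate}
\item Over a regular noetherian scheme, a rational section of a smooth proper family of curves of positive genus is defined everywhere, since the fibers contain no rational curve (\cite{GLL}, Proposition 6.2).
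\item Let $Y$ be an integral smooth scheme over a noetherian local domain $R$, with a section whose closed point is $y$. The completion $R[[y_1,\dots,y_m]]$ of $Y$ along the section is faithfully flat over $\cO_{Y,y}$. Hence a rational function whose expansion lies in this ring is regular at $y$.
\end{enumerate}
\end{remark}

From here to the end of \S\ref{suff-s}, the scheme $S$ is \emph{normal}.

\begin{definition}\label{def-adm}
A curve $X$ over $K$ is \emph{admissible} if it is not a projective conic, and
\begin{enumerate}[{\rm (i)}]
\item for each $\xi\in S$ of codimension $1$, it has a N\'eron model $N(\xi)$ over $\cO_{S,\xi}$ which is a separated scheme;
\item it has a smooth separated model $\cX$ of finite type over a dense open $U\subseteq S$ such that $\cX_{(\xi)}\to N(\xi)$ is an open immersion for every $\xi\in U$ of codimension $1$.
\end{enumerate}
We also put $N(\eta)=X$.
\end{definition}

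\begin{lemma}\label{adm}
Proper curves of positive genus are admissible. If $S$ is excellent, so are affine curves other than $\A^1_K$.
\end{lemma}

\begin{proof}
Property (i) is \cite{LT}, Theorems 1.1 and 1.3. For (ii) we may assume that $S=\Spec A$ has positive dimension. Let $\Lambda$ be obtained from $A[x]$ by inverting the polynomials that lie in no $\p A[x]$ with $\p$ of height one. Every ideal of $A[x]$ contains a polynomial whose coefficients generate the coefficients of all its members. So the nonzero primes of $\Lambda$ are the $\p\Lambda$, and $\Lambda$ is a Dedekind domain, excellent if $A$ is.

The same theorems give a N\'eron model $N'$ of $X_{K(x)}$ over $\Lambda$; note that an isomorphism $X_{K(x)}\cong\A^1$ would specialize to $K$. Choose any smooth separated model $\cX$ of finite type over a dense open of $S$. Then $\cX_\Lambda\to N'$ is \'etale over almost all $\p\Lambda$. Over $\Lambda_{\p\Lambda}$ it factors through the base change of $N(\p)$. Thus $\cX_{(\p)}\to N(\p)$ is \'etale for almost all $\p$. Being separated and birational, it is then an open immersion.
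\end{proof}

Let $X$ be admissible, let $R$ be a test ring with fraction field $L$, and let $\sigma\in X(R_K)$. Denote by $\widehat\cO_\sigma$ the completed local ring of $X_L$ at $\sigma$. The letter $\q$ always denotes a height one prime of $R$. By flatness, its image $\xi\in S$ has codimension $\le1$. The point $\sigma$ extends to a section $\sigma_\q$ of
$$N_\q:=N(\xi)\times_S\Spec R_\q .$$
The completion of $N_\q$ along $\sigma_\q$ is a subring $B_\q\subseteq\widehat\cO_\sigma$, isomorphic to a power series ring in one variable over $R_\q$.

\begin{definition}
A uniformizer $t$ of $\widehat\cO_\sigma$ is a \emph{coordinate at $\q$} if $B_\q=R_\q[[t]]$. It is a \emph{coordinate} for $\sigma$ if it is a coordinate at every $\q$. For $n\ge1$, it is an \emph{$n$-coordinate} if, for every $\q$, it is congruent modulo $t^{n+1}$ to a coordinate at $\q$.
\end{definition}

\begin{lemma}\label{denom}
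\leavevmode
\begin{enumerate}[{\rm (1)}]
\item Let $t$ be a uniformizer and $n\ge1$. For almost all $\q$, $t$ is congruent modulo $t^{n+1}$ to a coordinate at $\q$.
\item Let $t$ be a coordinate. Every regular function on $X_L\setminus\{\sigma\}$ lies in $R((t))\otimes_RL$, every regular differential on $X_L$ lies in $R[[t]]\,dt\otimes_RL$, and $\cO(X)\subseteq R[[t]]\otimes_{\cO_S}K$.
\end{enumerate}
\end{lemma}

\begin{proof}
After shrinking $U$, the point $\sigma$ is a section of $\cX$ over the preimage of $U$ in $\Spec R$. For $\q$ in this preimage, $B_\q$ is the completion of $\cX_{R_\q}$ along $\sigma$. A finite jet, a function or a differential spreads out over a dense open of $\Spec R$. This gives (1), and shows that the expansions in (2) have coefficients in $R_\q$ for almost all $\q$. At each remaining $\q$, a power of a uniformizer of $R_\q$ removes the pole along the component of the special fiber of $N_\q$ met by $\sigma_\q$. Now use $R=\bigcap R_\q$. An element of $\cO(X)$ has no such pole when $\q$ lies over $\eta$, so its denominator can be taken from $S$.
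\end{proof}

\section{Formal coordinates and N\'eron models}\label{crit-s}

\subsection{Main statement}

\begin{theorem}\label{crit}
Let $S$ be normal and let $X$ be an admissible curve over $K$. Then $X$ has a N\'eron model over $S$ if and only if, for every test ring $R$, every $\sigma\in X(R_K)$ has a coordinate.
\end{theorem}

The condition is necessary. Indeed, if $N$ is a N\'eron model, then $\sigma$ extends to a section of $N_R$. The completion along this section is a ring $R[[t]]$, and $t$ is a coordinate because $N_{(\xi)}=N(\xi)$.

For the converse we may assume $S$ affine. As in \cite{Po1}, the N\'eron model will be glued from smooth models.

\subsection{Construction of charts}

Let $T$ be an affine smooth $S$-scheme. A \emph{chart} over $T$ is a smooth separated $T$-scheme $W$ of finite type, with a $K$-morphism $\phi\colon W_K\to X$, such that the induced morphism
$$W_{(\xi)}\to N(\xi)\times_ST$$
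is an open immersion for every $\xi\in S$ of codimension $\le1$. Charts are preserved by base change along any $S$-morphism $T'\to T$ of affine smooth $S$-schemes.

\begin{proposition}\label{chart}
Let $R=\cO_{T,y}$, and let $\sigma\in X(R_K)$ have a coordinate $t$. After shrinking $T$ around $y$, there is a chart $W$ over $T$ with a section extending $\sigma$. The completion of $W_R$ along this section is $R[[t]]$.
\end{proposition}

\begin{proof}
We imitate the construction of a Weierstrass model. Let $C$ be the regular compactification of $X_L$, and put
$$A_n=H^0(C,\cO(n\sigma))\cap R((t)).$$

\emph{Step 1: for all large $n$, there is $h_n\in A_n$ with leading term $t^{-n}$.} By Lemma~\ref{denom}, $H^0(C,\omega_C)$ has a basis $\omega_1,\dots,\omega_g$ in $R[[t]]\,dt$. Consider the vectors $v_n=(\operatorname{Res}t^{-n}\omega_i)_i\in R^g$. As $R$ is noetherian, $v_n$ is an $R$-linear combination of $v_1,\dots,v_{n-1}$ for all large $n$. By Serre duality there is then $h_n\in H^0(C,\cO(n\sigma))$ whose polar part is a monic polynomial of degree $n$ in $R[t^{-1}]$. We take its constant term to be $0$.

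Suppose $h_n\notin R_\q((t))$ for some $\q$. By Lemma~\ref{denom}, multiplication by a suitable positive power of a uniformizer of $R_\q$ brings $h_n$ into $R_\q((t))$ with nonzero reduction. This reduction lies in $t\,k(\q)[[t]]$. Multiply further by the $n$-th power of a local equation of $\sigma_\q$. We get a function on $N_\q$ which is regular at the closed point of $\sigma_\q$, and whose restriction to the special fiber vanishes there to a finite order $>n$. Near that point its zero scheme is flat and quasi-finite over $R_\q$, so its generic fiber has degree $>n$. But $h_n$ has only $n$ zeros on $C$. Hence $h_n\in A_n$.

\emph{Step 2: a smooth model.} The graded ring $\bigoplus A_n/A_{n-1}$ is a subalgebra of $R[t^{-1}]$ containing a positive power of $t^{-1}$. It is therefore finitely generated, and so is $\bigoplus A_n$. Fix a large $n$ and put
$$E=\bigcup_{m\ge0}(h_nh_{n+1})^{-m}A_{m(2n+1)}\subseteq R[[t]],\qquad u=h_n/h_{n+1}\in E.$$
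Then $E$ is a finitely generated $R$-algebra, and $\Spec(E\otimes L)$ is an open subset of $C$ by Lemma~\ref{denom}. If $f/(h_nh_{n+1})^m\in E$ has constant term $0$, then $f\in A_{m(2n+1)-1}$, so this element is the product of $u$ and $fh_{n+1}^2/(h_nh_{n+1})^{m+1}\in E$. Thus $E/uE=R$, and $R[u]/(u^j)\cong E/u^jE$ for all $j$. Hence $R[u]\to E$ is \'etale along $u=0$. Note that $R[[u]]=R[[t]]$.

Spreading out a neighborhood of $u=0$, we get a smooth separated $W\to T$ with a section $\sigma$, and a rational map $\phi\colon W_K\dashrightarrow X$. If $X$ is proper, $\phi$ is a morphism by Remark~\ref{facts}(1). If $X$ is affine, then $\cO(X)\subseteq\cO_{W,\sigma(y)}\otimes K$ by Lemma~\ref{denom} and Remark~\ref{facts}(2). So $\phi$ is again a morphism after shrinking $W$ and $T$. We may also assume that $T$ is integral and that $W\to T$ has connected fibers (\cite{EGA}, 15.6.5).

\emph{Step 3: $W$ is a chart.} The morphism $W_{(\xi)}\to N(\xi)\times_ST$ is separated and birational, so it suffices to see that it is \'etale. This is true over the generic point of $T$. Hence the divisor of its Jacobian is a combination of fibers over points $\q\in T$ of codimension $1$, and it is enough to check \'etaleness at the points $\sigma(\q)$. For $\q\in\Spec R$ this is the equality $B_\q=R_\q[[u]]$. It also holds for almost all $\q\in T$, by Definition~\ref{def-adm}(ii). We remove from $T$ the closures of the remaining ones, which do not contain $y$.
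\end{proof}

\begin{lemma}\label{lift}
Let $(W,\phi)$ be a chart over $T$ with a section $\sigma$. Let $Y\to T$ be smooth with a section $\tau$, and let $f\colon Y_K\to X$ satisfy $f\tau=\phi\sigma$. Then on a neighborhood of $\tau(T)$ there is a $T$-morphism $g$ to $W$ with $g\tau=\sigma$ and $\phi g=f$.
\end{lemma}

\begin{proof}
We may assume that $T$ and $Y$ are integral. Since $W_K$ is open in $X\times_KT_K$, the morphism $f$ defines a rational map $g\colon Y\dashrightarrow W$. Let $y\in T$ and $R=\cO_{T,y}$, and let $\q\subset R$ lie over $\xi$. The extension $Y_{(\xi)}\to N(\xi)\times_ST$ of $f$ sends $\tau(\q)$ to $\sigma(\q)\in W_{(\xi)}$, so $g$ is defined at $\tau(\q)$. For $h\in\cO_{W,\sigma(y)}$, the expansion of $g^*h$ along $\tau$ therefore has its coefficients in $\bigcap R_\q=R$. By Remark~\ref{facts}(2), $g$ is defined at $\tau(y)$. The two equalities hold generically, hence everywhere by separatedness.
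\end{proof}

\subsection{Proof of Theorem \ref{crit}}

Let $T$ be integral, with function field $L$. A point of a chart over $T$ is determined by its local ring in $L(X)$. Glue all the charts over $T$ by identifying points with the same local ring. The result is a smooth $T$-scheme $M(T)$, and $M(T)_K=X\times_KT_K$ because $\cX\times_ST$ is a chart. For disconnected $T$ we take the disjoint union over its components.

If $T'\to T$ is smooth, the local isomorphism $M(T)\times_TT'\to M(T')$ is an open immersion. Indeed, suppose two points have the same local ring $O$. By faithful flatness, their images in $M(T)$ both have local ring $O\cap L(X)$. So the two points lie in a single chart $W\times_TT'$, and they are equal.

Let $M=\coprod M(T)$, where $T$ runs through the affine \'etale $S$-schemes. For two of them, put
$$E_{T,T'}=\bigl(M(T)\times_ST'\bigr)\cap\bigl(T\times_SM(T')\bigr)\subseteq M(T\times_ST').$$
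This scheme is \'etale over $M(T)$ and over $M(T')$, and its map to $M(T)\times_SM(T')$ is a monomorphism. The $E_{T,T'}$ form an equivalence relation on $M$, transitivity being checked in $M(T\times_ST'\times_ST'')$. The quotient $N$ is a smooth algebraic space over $S$ with $N_K=X$. We verify the mapping property for a smooth $S$-scheme $Y$.

\emph{Uniqueness.} Take two morphisms $Y\to N$ that agree on $Y_K$. Working \'etale locally on $Y$, we may assume $Y$ affine and lift them to $M(T)$ and $M(T')$. They give two sections $\sigma_1,\sigma_2$ of
$$M(T\times_ST')\times_{T\times_ST'}Y\subseteq M(Y),$$
and it suffices to show that $\sigma_1=\sigma_2$. Locally on $Y$, these sections lie in charts $W_1,W_2$. By Lemma~\ref{lift}, applied in both directions, the birational map $W_1\dashrightarrow W_2$ identifies a neighborhood of $\sigma_1$ with a neighborhood of $\sigma_2$, and takes $\sigma_1$ to $\sigma_2$. So $\sigma_1=\sigma_2$ in $M(Y)$.

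\emph{Existence.} Let $f\colon Y_K\to X$, and let $y\in Y$ lie over $s\in S$. By uniqueness and descent, it suffices to extend $f$ to an \'etale neighborhood of $y$. By hypothesis and Proposition~\ref{chart}, after shrinking $Y$ there is a chart $W$ over $Y$ with a section $\sigma$ such that $\phi\sigma=f$. Apply Lemma~\ref{lift} to $\mathrm{pr}_2\colon Y\times_SY\to Y$, the diagonal section and $f\circ\mathrm{pr}_1$. We get a neighborhood $\Omega$ of the diagonal and a morphism $\Omega\to W$ lifting $f\circ\mathrm{pr}_1$.

The set $\mathrm{pr}_2(\Omega\cap\mathrm{pr}_1^{-1}(y))$ is a nonempty open subset of $Y_s$. So it meets the image of an $S$-morphism $T\to Y$ with $T$ affine and \'etale over $S$ (\cite{BLR}, 2.2/13--14). The preimage $\Omega'$ of $\Omega$ in $Y\times_ST$ is an \'etale neighborhood of $y$, and
$$\Omega'\to W\times_YT\to M(T)\to N$$
extends $f$. \qed

\section{N\'eron models of smooth curves}\label{suff-s}

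This section is devoted to the following result. By Lemma~\ref{adm}, and since condition (b) passes to smooth $S$-schemes, it contains the implication (b)$\Rightarrow$(a) of Theorem~\ref{main}.

\begin{theorem}\label{suff}
If $S$ satisfies condition {\rm (b)}, every admissible curve over $K$ has a N\'eron model over $S$.
\end{theorem}

\subsection{Comparison with the stable model}\label{compare}

In this subsection $S$ is only assumed normal, and $R$ is a test ring or the strict henselization of one. The definitions of \S\ref{basic} apply in both cases.

Let $Z\to\Spec R$ be an alteration with function field $L'$. Call a valuation ring of $L'$ \emph{nonexceptional} if it dominates some $R_\q$. These valuation rings are discrete, and their intersection is the integral closure of $R$ in $L'$. A line bundle on $Z$ is \emph{nef} if it has degree $\ge0$ on every integral curve in the closed fiber. The next statement is a form of the negativity lemma (cf.\ \cite{KM}, 3.39).

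\begin{lemma}\label{neg}
Let $\cF$ be an iterated extension of nef line bundles on $Z$, and let $\lambda\colon\cF\to L'$ be $\cO_Z$-linear. If $\lambda(\cF\otimes O)\subseteq O$ for every nonexceptional $O$, then the local sections of $\lambda(\cF)$ are integral over $\cO_Z$.
\end{lemma}

\begin{proof}
Since $Z$ is noetherian, it suffices to show that $v(\lambda(\cF))\ge0$ for every discrete valuation $v$ of $L'$ with a center on $Z$. We may assume $\lambda\ne0$ and, after blowing up, that $\mathcal J=\lambda(\cF)$ is invertible. On any integral curve, one of the graded pieces of $\cF$ maps nontrivially to the restriction of $\mathcal J$. So $\mathcal J$ is nef.

Choose an ample invertible sheaf $\mathcal H\subset L'$. Multiplying it by an element of $R$, we may assume $\mathcal H\subseteq\cO_Z$. For $m\ge1$ the sheaf $\mathcal J^m\mathcal H$ is ample, so some power of it is generated by global sections. These sections lie in every nonexceptional $O$, hence are integral over $R$. Thus $m\,v(\mathcal J)+v(\mathcal H)\ge0$ for all $m$, and $v(\mathcal J)\ge0$.
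\end{proof}

\begin{lemma}\label{disc}
Let $O$ be a discrete valuation ring, and let $(\cC,\infty_1,\dots,\infty_r,\sigma)$ be a stable pointed curve over $O$ with smooth generic fiber $C$. Let $W$ be a smooth $O$-model of $C\setminus\{\infty_1,\dots,\infty_r\}$ to which $\sigma$ extends. Let $O[[z]]$ and $O[[t]]$ be the completions of $\cC$ and $W$ along $\sigma$, with $z$ and $t$ vanishing on $\sigma$. Then $z\in at(1+tO[[t]])$ for some nonzero $a\in O$.
\end{lemma}

\begin{proof}
We may enlarge $O$ so that its residue field is algebraically closed. Let $w\in W$ be the closed point of $\sigma$. We claim that $W\dashrightarrow\cC$ is defined at $w$.

If not, resolve it near $w$ by a minimal sequence of blowing-ups of closed points. The last exceptional curve $E\cong\mathbb P^1$ maps birationally onto a component of the special fiber of $\cC$. So $E$ has multiplicity one, and therefore meets the rest of the special fiber in a single point. At the other points of $E$ the map to $\cC$ is a local isomorphism, by Zariski's Main Theorem. Their images are thus smooth points. They lie on no $\infty_i$, since the generic fiber of $W$ omits the $\infty_i$. So $E$ carries at most two special points, contradicting stability. This proves the claim.

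Now a local equation of $\sigma$ in $\cC$ is an element of $\cO_{W,w}$ whose horizontal divisor is $\sigma$. It is therefore the product of an element of $O$ and a local equation of $\sigma$ in $W$, and the lemma follows.
\end{proof}

Let $X$ be admissible, let $\sigma\in X(R_K)$, and let $t$ be a $1$-coordinate. Over a finite extension $L'$ of $L$, the curve $X$ is the complement of $r$ rational points in a smooth proper curve of genus $g$, with $(g,r)\ne(0,0)$.

Suppose $(g,r)\ne(0,1)$. Marking these points and $\sigma$ gives a stable curve. By the properness of $\overline{\mathcal M}_{g,r+1}$ \cite{Kn} and Chow's lemma, after enlarging $L'$ it extends to a stable pointed curve over an alteration $Z$ of $\Spec R$. The conormal bundle $\psi$ of $\sigma$ is nef in every characteristic. This is \cite{Ke}, Theorem 0.4, apart from $\overline{\mathcal M}_{0,3}$, which is a point, and $\overline{\mathcal M}_{1,1}$, where $\psi$ is the Hodge bundle. Cover $Z$ by finitely many affine opens $U_i$ over which the completion along $\sigma$ is $\cO(U_i)[[z_i]]$, and write
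\begin{equation}\label{ui}
z_i=a_iu_i,\qquad a_i\in L'^\times,\quad u_i\in t+t^2L'[[t]].
\end{equation}
By Lemma~\ref{disc}, applied to $N_\q\otimes O$, the map $\psi\to L'$ given by $z_i\mapsto a_i$ satisfies the hypothesis of Lemma~\ref{neg}. So $a_i$ is integral over $\cO(U_i)$. Replacing $Z$ by a finite birational cover if it is not normal, we may assume $a_i\in\cO(U_i)$.

If $(g,r)=(0,1)$, let $Z=U_1$ be any finite alteration with function field $L'$. Let $u_1\in t+t^2L'[[t]]$ be an affine coordinate on $X_{L'}\cong\A^1$.

\begin{proposition}\label{integral}
In both cases the following holds.
\begin{enumerate}[{\rm (1)}]
\item $u_j\in u_i+u_i^2\,\cO(U_i\cap U_j)[[u_i]]$.
\item Let $\p\in\Spec R$, and let $t'\equiv t\bmod t^2$ be an $n$-coordinate over $R_\p$. In the expansion of $u_i$ in powers of $t'$, the coefficients of $t',\dots,t'^n$ are integral over $\cO(U_i)\otimes_RR_\p$.
\end{enumerate}
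\end{proposition}

\begin{proof}
(1) We have $z_j=\sum_{k\ge1}b_kz_i^k$ with $b_k\in\cO(U_i\cap U_j)$ and $b_1$ a unit. Then $a_j=b_1a_i$ and $u_j=\sum_k(b_k/b_1)a_i^{k-1}u_i^k$.

(2) By (1), the modules spanned by $u_i,\dots,u_i^n$ in $L'[[t]]/(t^{n+1})$ glue to a bundle $\cF$ on $Z$, which is an iterated extension of trivial line bundles. Let $O$ be a nonexceptional valuation ring centered in $U_i$ and dominating $R_\q$, with $\q\subseteq\p$. Let $t_\q\equiv t'\bmod t^{n+1}$ be a coordinate at $\q$. Then $u_i\in O[[t_\q]]$ by Lemma~\ref{disc}. When $(g,r)=(0,1)$, this holds because the horizontal divisor of $u_1$ on $N_\q\otimes O$ is $\sigma$ and its linear coefficient is $1$. Now apply Lemma~\ref{neg} over $R_\p$ to the maps $\cF\to L'$ given by the coefficients of $t',\dots,t'^n$.
\end{proof}

\subsection{Classes that extend to an alteration}

The next proposition combines two known ideas. One is the killing of coherent cohomology by finite covers (see \cite{Bh}). The other is the relation between $H^1(\cO)$ and families of divisor classes (see \cite{Bou}). We use Popescu's theorem that a regular homomorphism of noetherian rings is a filtered colimit of smooth ones \cite{Pop}. We also use the following theorem of Witaszek (\cite{Wi}, Theorem 1.2): \emph{a line bundle on a scheme proper over an excellent base is relatively semiample if it is so after base change to $\mathbb Q$ and is semiample on every fiber of positive characteristic.}

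\begin{proposition}\label{vanish}
Suppose $S$ satisfies condition {\rm (b)}. Let $R$ be a test ring of dimension $\ge2$, let $V$ be its punctured spectrum, and let $\gamma\in H^1(V,\cO_V)=H^2_\m(R)$. Suppose that, for some alteration $Z\to\Spec R$, the pull-back of $\gamma$ to $Z_V$ extends to a class $\gamma'\in H^1(Z,\cO_Z)$. Then $\gamma=0$.
\end{proposition}

\begin{proof}
{\bf Case 1:} \emph{the residue characteristic is $p>0$.} As $\Spec R[1/p]\subseteq V$ is affine, $\gamma'$ is killed by a power of $p$. Descend $(Z,\gamma')$, with this property, to $(Z_0,\gamma_0)$ over a finitely generated subring $R_0\subseteq R$. Let $P\to Z_0$ be the $\mathbb P^1$-bundle compactifying the $\mathbb G_a$-torsor of class $\gamma_0$. Its section at infinity $\Sigma$ has trivial normal bundle.

Over $\mathbb Q$ the torsor is trivial, so $\cO(\Sigma)$ is globally generated there. On a fiber of $Z_0\to\Spec R_0$ of positive characteristic, the Frobenius iterates of $\gamma_0$ are linearly dependent. So the torsor carries a function which is locally a monic polynomial of positive degree, and $\cO(\Sigma)$ is semiample on that fiber of $P$. By Witaszek's theorem, some $\cO(m\Sigma)$ with $m>0$ is globally generated.

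Pull everything back to $Z$. The restrictions to $\Sigma\cong Z$ of the sections of $\cO(m\Sigma)$ have no common zero, so they generate the unit ideal of $H^0(Z,\cO_Z)$. Hence some section vanishes nowhere on $\Sigma$. Its zero scheme lies in the torsor and is finite and flat over $Z$. A reduced irreducible component of it is an alteration $Z'$ of $\Spec R$ on which $\gamma'$ vanishes. The domain $R'=H^0(Z',\cO_{Z'})$ is finite over $R$, and $H^2_\m(R')$ injects into $H^1(Z'_V,\cO)$ by the Leray spectral sequence. So $\gamma$ dies in $H^2_\m(R')$, and $\gamma=0$ by condition (b).

{\bf Case 2:} \emph{$R$ is a $\mathbb Q$-algebra.} Descend $(Z,\gamma')$ to $(Z_0,\gamma_0)$ over a finitely generated $\mathbb Q$-subalgebra $R_0$. By Grothendieck's existence theorem, the cocycle $\exp(x\gamma_0)$ defines a line bundle on $Z_0\otimes_{R_0}R_0[[x]]$. The map $R_0\to R_0[[x]]$ is regular, so by Popescu's theorem this bundle is defined over a smooth $R_0$-algebra. Base change to $R$ and localize. We obtain a local ring $R_1$ of a smooth $R$-scheme, an $R$-homomorphism $R_1\to R[\epsilon]$ with $\epsilon^2=0$, and a line bundle $\mathcal L$ on $Z_{R_1}$ whose pull-back to $Z[\epsilon]$ has class $1+\epsilon\gamma'$.

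The morphism $Z\to\Spec R$ is finite and flat, of some degree $d$, over an open $V_1\subseteq V$ containing all height one primes. The norm of $\mathcal L$ is a line bundle on $V_1\times_RR_1$. It is trivial, because $R_1$ is factorial. Its pull-back to $V_1[\epsilon]$ has class $1+\epsilon d\gamma$, so $\gamma|_{V_1}=0$. As $R$ is normal, $H^1(V,\cO)\to H^1(V_1,\cO)$ is injective, and $\gamma=0$.
\end{proof}

\subsection{Proofs of Theorems \ref{suff} and \ref{all}}\label{suff-proof}

\begin{proof}[Proof of Theorem~\ref{suff}]
By Theorem~\ref{crit}, we must find a coordinate for each $\sigma\in X(R_K)$. By Lemma~\ref{denom}(1) and factoriality, any uniformizer has an $L^\times$-multiple which is a $1$-coordinate. So it suffices to prove the following claim: \emph{if $t$ is an $n$-coordinate, then $t+ct^{n+1}$ is an $(n+1)$-coordinate for some $c\in L$.} The successive corrections then converge to a coordinate.

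For each $\q$, the $c$ that work at $\q$ form a coset $c_\q+R_\q$ in $L$. By Lemma~\ref{denom}(1), this coset is $R_\q$ for almost all $\q$. We argue by induction on $\dim R$, the case $\dim R\le1$ being clear. By induction there is a solution over $R_\p$ for each $\p$ in the punctured spectrum $V$, hence on a neighborhood of $\p$. The local solutions form an $\cO_V$-torsor. We must show that its class $\gamma$ is zero.

Take $Z$ and $u_i$ as in \S\ref{compare}, and let $c_i\in L'$ be the coefficient of $t^{n+1}$ in $u_i$. The lower coefficients are integral over $\cO(U_i)$, by Proposition~\ref{integral}(2). For $k\ge2$, the coefficient of $t^{n+1}$ in $u_i^k$ involves only these lower coefficients. So $c_j-c_i$ is integral over $\cO(U_i\cap U_j)$, by Proposition~\ref{integral}(1).

If $c$ is a solution over $R_\p$ and $t'=t+ct^{n+1}$, the coefficient of $t'^{n+1}$ in $u_i$ is $c_i-c$. It is integral over $\cO(U_i)\otimes_RR_\p$, again by Proposition~\ref{integral}(2). Cover $V$ by finitely many affine opens carrying solutions $c$. After replacing $Z$ by a finite birational cover, the finitely many integral elements $c_j-c_i$ and $c_i-c$ become regular. Then the sheaves $c_i+\cO_{U_i}$ glue to an $\cO_Z$-torsor whose restriction to $Z_V$ is the pull-back of $\gamma$. By Proposition~\ref{vanish}, $\gamma=0$.
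\end{proof}

\begin{proof}[Proof of Theorem~\ref{all}]
Existence follows from Lemma~\ref{adm} and Theorem~\ref{suff}. Conversely, let $X$ be $\A^1_K$ or a projective conic. An infinite integral noetherian scheme has infinitely many points of codimension $1$. So there is one, $\xi$, such that $X$ becomes $\A^1$ or $\mathbb P^1$ over the fraction field of $\cO^{\mathrm{sh}}_{S,\xi}$. Let $\pi$ be a uniformizer at $\xi$. If a N\'eron model existed, the automorphism $x\mapsto x/\pi$ would extend to it over $\cO^{\mathrm{sh}}_{S,\xi}$. It would act by $1/\pi$ on the conormal module of the zero section, which is impossible.
\end{proof}

\begin{remark}
Assume condition (b), and let $X_U\to U$ be a smooth proper family of curves of positive genus over a dense open of $S$. Then the N\'eron model $N$ of its generic fiber $X$ satisfies $N_U=X_U$. Indeed, for $Y$ smooth over $U$, the graph of a morphism $Y_K\to X$ extends to a Cartier divisor on $X_U\times_UY$. The resulting morphism $Y\to\operatorname{Pic}^1_{X_U/U}$ factors through the closed subscheme $X_U$. So $N$ is also the N\'eron model of $X_U$ in the sense of \cite{Po2}.
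\end{remark}

\section{The conditions on the base scheme}\label{nec-s}

\begin{theorem}\label{nec}
If $S$ has property {\rm (a)} of Theorem~\ref{main}, then it satisfies condition {\rm (b)}.
\end{theorem}

We deduce it from two lemmas.

\begin{lemma}\label{normal}
If some curve $X$ with a $K$-point has a N\'eron model $N$ over $S$, then $S$ is normal.
\end{lemma}

\begin{proof}
Let $R=\cO_{S,s}$ and let $a\in K$ be integral over $R$. Let $\sigma\in N(S)$. The strict local ring of $N$ at $\sigma(s)$ is the henselization $H$ of $R^{\mathrm{sh}}[u]$ at $(\m,u)$, with $\sigma$ given by $u=0$. The ring $H\otimes_RR[a]$ is finite over $H$, hence a product of henselian local rings. So $u\mapsto au$ extends to a homomorphism
$$H\to H\otimes_RR[a]\to H\otimes_RK .$$
This defines a point of $X(H\otimes_RK)$, which extends to $g\colon\Spec H\to N$. By uniqueness, $g$ restricts to $\sigma$ on $u=0$. Its differential along $u=0$ is an endomorphism of $R^{\mathrm{sh}}du$ which is generically multiplication by $a$. Hence $a\in R^{\mathrm{sh}}\cap K=R$.
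\end{proof}

An \emph{affine line bundle} is a Zariski locally trivial $\A^1$-bundle with transition maps $x'=\alpha x+\beta$.

\begin{lemma}\label{bundle}
Suppose $S$ is normal and has property {\rm (a)}. Let $R$ be a test ring, and let $V\subseteq\Spec R$ be an open subset containing all primes of height $\le1$. An affine line bundle over $V$ is trivial if it contains a divisor which is finite and flat of degree $d>0$ over $V$.
\end{lemma}

\begin{proof}
Let $\ell$ be a prime number invertible in $R$. Replacing the divisor by a multiple, we may assume that $\ell\mid d$ and $d\ge6$. In a local affine coordinate $x$, the divisor is defined by a monic polynomial $F_0(x)$, which is multiplied by $\alpha^d$ under a change of coordinate. The polynomials of degree $<d$ with the same transformation rule form a vector bundle on $V$. As $V$ is quasi-affine, this bundle is generated by global sections $F_1,\dots,F_r$.

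Over $V'=V\times\Spec\mathbb Z[y_1,\dots,y_r]$, the equations
$$w^\ell=F(x):=F_0(x)+\sum_jy_jF_j(x),\qquad w'=\alpha^{d/\ell}w,$$
define a cyclic cover $\mathcal Y$ of the $\mathbb P^1$-bundle compactifying our bundle. The cover is \'etale over $x=\infty$. It has the section $\sigma$ given by $1/x=0$ and $w/x^{d/\ell}=1$.

Locally on $V$, the polynomial $F$ defines a smooth morphism from $V'$ to the space of monic polynomials of degree $d$. So at a point of $V'$ of codimension $\le1$, it has at least $d-2\ge4$ simple roots. The fiber of $\mathcal Y$ there is geometrically integral, of positive geometric genus by the Hurwitz formula. The generic fiber $X$ is smooth. By (a), $X$ has a N\'eron model over the test ring $R_1=R[y]_{(\m,y)}$. So $\sigma$ has a coordinate $t$ over $R_1$, by Theorem~\ref{crit}.

Let $\q$ be a height one prime of $R_1$; it lies in $V'$. The smooth locus of $\mathcal Y$ over $(R_1)_\q$ maps birationally to the N\'eron model at $\q$. Its special fiber is not contracted, because exceptional curves over a regular surface are rational. The map is therefore \'etale, and $1/x$ is a coordinate at $\q$ for every affine coordinate $x$ defined near $\q$.

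Now write $1/t=ax+b+O(1/x)$. By the above and normality, $a$ is a unit and $b$ is regular wherever $x$ is an affine coordinate. The function $ax+b$ does not depend on the choice of $x$. It trivializes the bundle over $V\times_RR_1$, and we restrict to $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nec}]
By Lemma~\ref{normal}, applied to an elliptic curve, $S$ is normal. Let $R$ be a test ring. A Weil divisor on $\Spec R$ defines a line bundle on some $V$ as in Lemma~\ref{bundle}. Its total space contains the zero section, so it is trivial. Hence $R$ is factorial.

Now let $\dim R\ge2$, let $V$ be the punctured spectrum, and let $\gamma\in H^1(V,\cO)$ die in $H^2_\m(R')$. The torsor of class $\gamma$ has a section over $V\times_RR'$. In a local affine coordinate, this section is an element of the fraction field of $R'$ which is integral over $\cO_V$. Its characteristic polynomial over $L$ has coefficients in $\cO_V$, and these polynomials define a divisor that is finite and flat over $V$. By Lemma~\ref{bundle} the torsor has a section, so $\gamma=0$.
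\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
We check condition (b).

(1) The hypothesis passes to test rings $R$. They are factorial by \cite{SGA2}, XI.3.14. If $R$ is regular, it is a direct summand of every finite extension, by Andr\'e's theorem \cite{An}. Otherwise $R$ has depth $\ge4$, and $H^2_\m(R)=0$.

(2) The trace splits every finite extension of domains of a normal domain containing $\mathbb Q$.

(3) In characteristic $p\in\{2,3,5\}$ we have $x^p\in(y^p,z^p)$. So at the origin the nonzero class $[x/yz]\in H^2_\m$ is killed by the Frobenius, which is finite.

In the other characteristics $S=\A^2/G$, where $G$ is the binary icosahedral group, which is perfect and of invertible order. Let $R$ be the strict henselization of a test ring over the origin, with residue field $k$. Then $\widetilde R=R\otimes_{\cO_S}\cO(\A^2)$ is a regular local ring with residue field $k$, and $R=\widetilde R^G$. So the class group of $R$ embeds in $H^1(G,\widetilde R^\times)=\operatorname{Hom}(G,k^\times)=0$. Moreover $R$ is a direct summand of $\widetilde R$, hence of every finite extension by \cite{An}. Both parts of condition (b) descend to the test ring by faithful flatness.
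\end{proof}

\section{N\'eron models of finite type}\label{ft-s}

We now prove Theorem~\ref{ft}. We may assume that $S$ is affine over an algebraically closed field $k$ of characteristic $0$. Let $X$ be proper of genus $\ge2$, with N\'eron model $N$. The idea is that the specialization of a section of $N$ is determined by a jet of bounded order of its tricanonical coordinates.

\subsection{The divisor of a section}

By stable reduction and equivariant resolution, there are a finite Galois extension $K'/K$, a smooth alteration $S'\to S$ with function field $K'$ on which the Galois group acts, and a simple normal crossings divisor $D\subset S'$, such that:
\begin{itemize}
\item $S'\setminus D\to S$ is \'etale;
\item $X_{K'}$ extends to a stable curve $\rho\colon\cC\to S'$, smooth outside $D$.
\end{itemize}
\'Etale locally, a node of $\cC$ has equation $xy=\theta$, where $\theta$ is a monomial in the local equations of $D$.

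Let $s\in S$ and $R=\cO^{\mathrm{sh}}_{S,s}$. Let $Z$ be a connected component of $S'\times_S\Spec R$, with function field $L'$. We still write $D$ for the preimage of $D$ in $Z$. Let $\sigma\in N(R)$. It defines a section of $\cC$ over $Z\setminus D$, by Remark~\ref{facts}(1), and over the generic points of $D$, by properness.

Recall the theorem of de Jong and Oort (\cite{dJO}; see also \cite{Mo}). A family of smooth stable pointed curves on the complement of a normal crossings divisor in a regular scheme extends to a stable family, provided it does so at the generic points of the divisor. Thus $(X_{L'},\sigma)$ extends to a stable pointed curve $\cC_\sigma\to Z$. Forgetting the point, we see that $\sigma$ is a section of $\cC$ over all of $Z$, and that $\cC_\sigma$ is its stabilization \cite{Kn}. In particular $\psi=\sigma^*\omega_{\cC/S'}$.

Choose a coordinate $t$ for $\sigma$. The $a_i$ of \eqref{ui} define an effective divisor $A_\sigma$ on $Z$, independent of $t$, with $\cO(-A_\sigma)\cong\psi$.

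\begin{lemma}\label{bound}
\leavevmode
\begin{enumerate}[{\rm (1)}]
\item Let $P$ be a prime divisor of $Z$ lying over a height one prime $\q$, with ramification index $e$. Then $\ord_PA_\sigma<e$. In particular, $A_\sigma$ is supported on $D$.
\item The multiplicities of $A_\sigma$ are bounded independently of $s$ and $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $O=R_\q^{\mathrm{sh}}$ and $O'=\cO^{\mathrm{sh}}_{Z,P}$, and let $I$ be the inertia group. Take the Weil restriction to $O$ of the smooth locus of $\cC_\sigma\otimes O'$, and then its $I$-fixed subscheme. This is a smooth $O$-model of $X$, whose tangent module along $\sigma$ is $(\psi^\vee\otimes O')^I=(a^{-1}O')^I\partial_t$, where $a$ is a local equation of $A_\sigma$ (\cite{Ed}, \S\S2--3). This model maps to $N$, so $(a^{-1}O')^I\subseteq O$. Hence $\ord_Pa<e$.

(2) First fix $s$ and $Z$, and let $\Gamma$ be an integral curve in the closed fiber of $Z$. We claim that $\deg(\sigma^*\omega_{\cC/S'}|_\Gamma)$ takes finitely many values as $\sigma$ varies. Let $\Gamma^\circ\subseteq\Gamma$ be a smooth dense open subset which meets only those components of $D$ that contain $\Gamma$.

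Suppose $\sigma(b)$ is a node $xy=\theta$ for some $b\in\Gamma^\circ$. Then $x(\sigma)$ and $y(\sigma)$ are nonunits dividing $\theta$, so they vanish on $\Gamma$. Hence $\sigma(\Gamma)$ lies in the singular locus of $\rho$, which leaves finitely many possibilities for $\sigma|_\Gamma$.

Otherwise $\sigma|_\Gamma$ is a $\Gamma^\circ$-integral point of a component of the smooth locus of $\cC\otimes k(\Gamma)$. These components are hyperbolic curves. Over a function field of characteristic $0$, the integral points of a hyperbolic curve have bounded height. This is the geometric form of the theorems of Siegel and Mordell (\cite{La}, \cite{Ma}, \cite{Gr}), together with de Franchis' theorem in the isotrivial case. The claim follows.

The divisors supported on $D$ form a finitely generated group, so finitely many curves $\Gamma$ suffice to test their numerical triviality. By Lemma~\ref{neg}, a numerically trivial divisor with no component over a height one prime is zero. So (1) and the claim leave only finitely many possibilities for $A_\sigma$, for our fixed $s$.

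Finally let $s$ be arbitrary. The multiplicity of $A_\sigma$ along a prime divisor lying over a component $D_j\subset S'$ of $D$ can be computed over the strict henselization of $S$ at the image of the generic point of $D_j$. There are finitely many such points.
\end{proof}

\subsection{Jets of sections}

The scheme $N(\xi)$ is of finite type for every $\xi$ of codimension $1$, and for almost all $\xi$ it comes from a fixed smooth proper model \cite{LT}. So $H^0(X,\omega_X^{\otimes3})$ has a basis $\alpha_0,\dots,\alpha_r$ whose members extend to $N$ in codimension one, hence everywhere by normality. A section $\sigma\in N(R)$ with coordinate $t$ then has the homogeneous coordinates
$$\mathbf x(\sigma)=\bigl((\alpha_i/dt^{\otimes3})|_{t=0}\bigr)_i\in R^{r+1}.$$

\begin{lemma}\label{jet}
There is an integer $n$ with the following property. Let $s\in S$ be a closed point and $\sigma\in N(R)$. Then $\mathbf x(\sigma)\not\equiv0\bmod\m^n$. If $\sigma'\in N(R)$ has homogeneous coordinates $\mathbf x'\in R^{r+1}$ with $\mathbf x'\equiv\mathbf x(\sigma)\bmod\m^n$, then $\sigma'(s)=\sigma(s)$.
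\end{lemma}

\begin{proof}
Choose $0\ne\delta\in\cO(S)$ with $\delta\,\rho_*\omega_{\cC/S'}^{\otimes3}\subseteq\sum\cO_{S'}\alpha_i$. Let $b$ be a closed point of $Z$, and let $\ord$ be the order valuation at $b$. Let $z$ be a local equation of the marked section of $\cC_\sigma$ above $b$, and let $a$ be as in \eqref{ui}. By Lemma~\ref{bound} there is a constant $c$, independent of $s$, $\sigma$ and $b$, which bounds $\ord a$, $\ord\delta$, and $\ord\theta$ for all nodes. Put $n=6c+1$.

\emph{Step 1: $\sigma'$ is close to $\sigma$ in $\cC_\sigma$.} A basis of $\rho_*\omega_{\cC/S'}^{\otimes3}$ at $b$ embeds $\cC$ in $\mathbb P^r$. In this basis, the entries of $\mathbf x(\sigma)$ generate the ideal $(a^3)$, whereas a vector in $\m^nR^{r+1}$ has entries of order $\ge n-c>3c$. This proves the first assertion. For the second we may assume $\sigma'\ne\sigma$. Dividing by an entry of least order, we see that the sections $\sigma,\sigma'$ of $\cC$ are congruent modulo $\m_b^{n-4c}$.

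If $\sigma(b)$ is a smooth point of $\rho$, then $\cC_\sigma=\cC$ near it. If it is a node $xy=\theta$, then \'etale locally $x/x(\sigma)-1$ is a coordinate on $\cC_\sigma$ along the marked section. The elements $x(\sigma)$ and $x(\sigma')$ divide $\theta$, so each is a unit times a monomial of degree $\le c$. By the congruence, the two monomials are equal, and $x(\sigma')/x(\sigma)-1\in\m_b^{n-5c}$. In both cases $\sigma'$ is a section of $\cC_\sigma$ at $b$, it passes through $\sigma(b)$, and
\begin{equation}\label{close}
\ord z(\sigma')\ge n-5c>\ord a .
\end{equation}

\emph{Step 2: $z(\sigma')/a$ is regular.} These functions define the divisor $\Delta=\sigma'^*(\sigma)-A_\sigma$ on $Z$. By Step 1, $\sigma$ and $\sigma'$ agree on the reduced closed fiber. Since $\cO(A_\sigma)\cong\sigma^*\cO(\sigma)$, the divisor $\Delta$ is numerically trivial.

Let $P$, $e$ and $I$ be as in Lemma~\ref{bound}(1) and its proof, and take $b\in P$. The group $I$ acts on $\cC_\sigma$ and fixes $\sigma(b)$, so we can choose $z$ to be an eigenvector for $I$. As $\sigma'$ and $t$ are defined over $L$, both $z(\sigma')$ and $a$ are eigenvectors with the same character as $z$. So $e$ divides $\ord_P\Delta$. But $\ord_P\Delta\ge-\ord_PA_\sigma>-e$, so $\ord_P\Delta\ge0$. By Lemma~\ref{neg}, $\Delta$ is effective. By \eqref{close}, $z(\sigma')/a\in\m_b$ for every $b$.

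\emph{Step 3.} Adjoining $z/a$ to the functions on a neighborhood of $\sigma(b)$ in $\cC_\sigma$ gives a smooth $\cO_{Z,b}$-scheme $W'$. By Step 2, $\sigma$ and $\sigma'$ are sections of $W'$ through the same closed point $w'$. The completion of $W'$ along $\sigma$ is $\cO_{Z,b}[[z/a]]$, which equals $\cO_{Z,b}[[t]]$ by Proposition~\ref{integral}(2).

Let $W$ be the base change to $R$ of a chart through $\sigma$ (Proposition~\ref{chart}), and let $h\in\cO_{W,\sigma(s)}\subseteq R[[t]]$. By Remark~\ref{facts}(2), $h$ is regular at $w'$. So $h(\sigma')\in L$ is regular at every closed point of $Z$, with value $h(\sigma(s))$. It therefore lies in $R$. Thus $\sigma'$ is a section of $W$ through $\sigma(s)$. Since $W$ maps to $N$, the lemma follows.
\end{proof}

\begin{lemma}\label{cover}
Let $Q$ be an affine $S$-scheme of finite type and let $n\ge1$. There are a smooth $S$-scheme $Y$ of finite type and an $S$-morphism $Y\to Q$ with the following property. For every closed point $s$, every element of $Q(R)$ is congruent modulo $\m^n$ to the image of an element of $Y(R)$.
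\end{lemma}

\begin{proof}
Write $S=V(g_j)\subseteq\A^m$, and let $Q$ be defined over $S$ by polynomials $F_l$. Local sections of $Q$ lift to local sections of the $\A^m$-scheme defined by $F_l=\sum_jg_jw_{lj}$, where the $w_{lj}$ are new variables. The restriction of that scheme to $S$ maps to $Q$. So we may assume $S=\A^m$.

Let $J_n(Q)$ be the affine $k$-scheme of finite type parametrizing a point $s\in\A^m$ together with a section of $Q$ modulo $\m_s^n$. Put $J_\infty=\varprojlim J_n(Q)$. A point of $J_\infty$ with residue field $k'$ is a section of $Q$ over a completed local ring of $\A^m_{k'}$. That ring is regular over $\cO(\A^m)$. By Popescu's theorem, the section factors through some $Y\to Q$ with $Y$ affine and smooth over $\A^m$.

Thus $J_\infty$ is covered by the preimages of the constructible sets $\operatorname{Im}(J_n(Y)\to J_n(Q))$. By compactness of the constructible topology, finitely many $Y$ suffice, and we take their disjoint union. A $k$-point of the image lifts to a $k$-point of $J_n(Y)$, and then to an element of $Y(R)$ by Hensel's lemma.
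\end{proof}

\begin{proof}[Proof of Theorem~\ref{ft}]
Let $Q\subseteq\A^{r+1}_S$ be the closure of the affine cone over the tricanonical image of $X$. Take $n$ from Lemma~\ref{jet} and $Y$ from Lemma~\ref{cover}. Discard the components of $Y$ that map to the vertex. The rational map $Y_K\dashrightarrow X$ is a morphism by Remark~\ref{facts}(1), and it extends to $Y\to N$.

Every $k$-point of $N$ is of the form $\sigma(s)$ with $\sigma\in N(R)$. Applying the two lemmas to $\mathbf x(\sigma)\in Q(R)$, we see that this point lies in the image of $Y$. A quasi-compact open subspace containing that image therefore contains all $k$-points of $N$, and so it equals $N$.
\end{proof}

\begin{example}\label{not-ft}
Let $k$ be any algebraically closed field, and let $d\ge3$ be invertible in $k$. Put $S=\Spec k[u,v]$ and $f=u^d+v^d$. The curve
$$X:\ x_0^d+x_1^d=fx_2^d$$
has a N\'eron model $N$ over $S$. It is a twist of the Fermat curve $C$ by the group $\mu_d$ acting on $x_2$.

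Let $\varphi\colon C\to C$ be a nonconstant $\mu_d$-equivariant morphism. It induces a map $(F_0:F_1)$ on $C/\mu_d=\mathbb P^1$, where $F_0,F_1$ are coprime forms of degree $\deg\varphi$. They are prime to $f$, because $\varphi$ maps fixed points of $\mu_d$ to fixed points. The point $\varphi(u:v:f^{1/d})$ descends to a section $\sigma\in N(S)$ with $x_0/x_1=F_0(u,v)/F_1(u,v)$.

Let $D_i\subset N$ be the closure of the divisor $x_i=0$ of $X$. Then $\sigma^{-1}(D_i)$ contains the scheme $V(F_i)$, since the two agree where $f\ne0$. If $N$ is of finite type, some nonzero $\delta\in k[u,v]$ vanishes on the scheme $D_0\cap D_1$, whose generic fiber is empty. Then $\delta\in(F_0,F_1)$, which bounds $\deg\varphi$.

But $\deg\varphi$ is unbounded in two cases. If $d=3$, take multiplication by an integer, with origin at a fixed point of $\mu_3$. If $k$ has characteristic $p>0$, take the $q$-power Frobenius, with $q$ a power of $p$ congruent to $1$ modulo $d$. In these cases $N$ is not of finite type.
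\end{example}

\begin{thebibliography}{99}

\bibitem{An} Y. Andr\'e, \emph{La conjecture du facteur direct}, Publ. Math. IH\'ES 127 (2018).

\bibitem{Bh} B. Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{Bou} J.-F. Boutot, \emph{Sch\'ema de Picard local}, Lecture Notes in Math. 632, Springer, 1978.

\bibitem{dJO} A. J. de Jong, F. Oort, \emph{On extending families of curves}, J. Algebraic Geom. 6 (1997).

\bibitem{Ed} B. Edixhoven, \emph{N\'eron models and tame ramification}, Compositio Math. 81 (1992).

\bibitem{GLL} O. Gabber, Q. Liu, D. Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. 164 (2015).

\bibitem{Gr} H. Grauert, \emph{Mordells Vermutung \"uber rationale Punkte auf algebraischen Kurven und Funktionenk\"orper}, Publ. Math. IH\'ES 25 (1965).

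\bibitem{EGA} A. Grothendieck, J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV}, Publ. Math. IH\'ES 20, 24, 28, 32.

\bibitem{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem{Ho1} D. Holmes, \emph{N\'eron models of jacobians over base schemes of dimension greater than 1}, J. reine angew. Math. 747 (2019).

\bibitem{Ho2} D. Holmes, \emph{Quasi-compactness of N\'eron models, and an application to torsion points}, arXiv:1604.01155.

\bibitem{HMOP} D. Holmes, S. Molcho, G. Orecchia, T. Poiret, \emph{Models of Jacobians of curves}, J. reine angew. Math. 801 (2023).

\bibitem{Ke} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).

\bibitem{Kim} Y.-J. Kim, \emph{The N\'eron model of a higher-dimensional Lagrangian fibration}, arXiv:2410.21193.

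\bibitem{Kn} F. Knudsen, \emph{The projectivity of the moduli space of stable curves II}, Math. Scand. 52 (1983).

\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{La} S. Lang, \emph{Integral points on curves}, Publ. Math. IH\'ES 6 (1960).

\bibitem{LT} Q. Liu, J. Tong, \emph{N\'eron models of algebraic curves}, Trans. Amer. Math. Soc. 368 (2016); arXiv:1312.4822, whose numbering we follow.

\bibitem{Ma} R. C. Mason, \emph{Diophantine equations over function fields}, Cambridge Univ. Press, 1984.

\bibitem{Mo} S. Mochizuki, \emph{Extending families of curves over log regular schemes}, J. reine angew. Math. 511 (1999).

\bibitem{Po1} T. Poiret, \emph{N\'eron models in high dimension: nodal curves, Jacobians and tame base change}, thesis, Leiden University, 2020.

\bibitem{Po2} T. Poiret, \emph{N\'eron models of Jacobians over bases of arbitrary dimension}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022).

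\bibitem{Pop} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).

\bibitem{Wi} J. Witaszek, \emph{Relative semiampleness in mixed characteristic}, Duke Math. J. 173 (2024); arXiv:2106.06088.

\end{thebibliography}

\end{document}
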